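\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Ps}{\mathcal{P}_\sigma}

\title[Prime divisors of generic linear recurrences]{Lower density close to one for prime divisors of generic linear recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a non-zero linear recurrence of integers whose characteristic polynomial has degree $d$ and Galois group $S_d$. We prove unconditionally that, for large $d$, the primes dividing some term have lower density at least $1-d^{-c\log d}$, where $c>0$ is absolute. J\"arviniemi obtained the bound $1/(d-1)$ under the generalized Riemann hypothesis. Under that hypothesis we improve his bound for every $d\ge4$, and for $d=4$ we reach his predicted bound $1-1/d!=23/24$.
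\end{abstract}

\maketitle

\section{Introduction}

A prime is called a prime divisor of an integer sequence if it divides one of the terms. We study how many primes have this property for a sequence $(a_n)$, not identically zero, which satisfies a linear recursion with monic characteristic polynomial $P\in\Z[x]$ of degree $d$. We call $(a_n)$ \emph{generic of order $d$} if $d\ge3$, the Galois group of $P$ is $S_d$, and no quotient of two distinct roots of $P$ is a root of unity. The last condition is automatic for $d\ge4$.

By P\'olya \cite{polya}, such a sequence has infinitely many prime divisors. For recurrences of order two the density of prime divisors is well understood, in general under the generalized Riemann hypothesis (GRH); see \cite{lagarias,moree-stevenhagen,stephens}.

For higher orders, Roskam \cite{roskamPD} obtained a positive lower density from the primes modulo which $P$ is irreducible, assuming a generalization of Artin's primitive root conjecture that is not known to follow from GRH. J\"arviniemi \cite{jarviniemi} proved under GRH that the lower density is at least $1/(d-1)$ for every generic sequence. This is the best bound we have found in the literature. He also predicted that almost all primes modulo which $P$ does not split completely are prime divisors, which would give the bound $1-1/d!$.

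Our main result removes GRH for large $d$, and leaves out a proportion of the primes smaller than any fixed power of $1/d$.

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $d_0$ such that the prime divisors of any generic sequence of order $d\ge d_0$ have lower density at least
$$1-d^{-c\log d}.$$
\end{theorem}

We say that $p$ has \emph{type} $(d_1,\ldots,d_s)$ if $P$ is, modulo $p$, a product of distinct irreducible polynomials of these degrees. Theorem \ref{thm:main} comes from the following equidistribution result.

\begin{theorem}\label{thm:general}
There is an absolute constant $c_0>0$ with the following property. Let $(a_n)$ be generic of order $d=d_1+\cdots+d_s$, and suppose that some $\ell\in\{d_1,\ldots,d_s\}$ satisfies
\begin{equation}\label{eq:criterion}
\sum_{i=1}^s\gcd(d_i,\ell)\le c_0\,\ell\log\ell.
\end{equation}
Then for all but $O(x^{3/4})$ primes $p\le x$ of type $(d_1,\ldots,d_s)$, every residue class modulo $p$ occurs in $(a_n)$ with a frequency that differs from $1/p$ by at most $1/p^2$. The implied constant depends on the sequence.
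\end{theorem}

The left side of \eqref{eq:criterion} is at most $d$. So it is enough that $P$ has a factor of degree at least a large constant times $d/\log d$ modulo $p$. In particular, for large $d$, almost all of the primes considered by Roskam are prime divisors, with no unproved hypothesis.

We have not computed $d_0$. For all orders we have the following conditional result.

\begin{theorem}\label{thm:grh}
Assume GRH, and let $(a_n)$ be generic. Consider the types which have exactly two parts, or exactly one even part. Almost all primes of these types are prime divisors of $(a_n)$. In particular, if $d=4$, then almost all primes modulo which $P$ does not split completely are prime divisors, and the lower density is at least $23/24$.
\end{theorem}

The type $(1,d-1)$ is the case proved in \cite{jarviniemi}, and Theorem \ref{thm:grh} adds further types for every $d\ge4$. For $d=4,5,6$ it gives the bounds $23/24$, $1/2$, $619/720$ in place of $1/3$, $1/4$, $1/5$. We do not obtain the predicted bound $1-1/d!$ for any $d\ne4$; see Section \ref{sec:discussion}.

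By GRH we mean the Riemann hypothesis for the Dedekind zeta functions of all number fields. Proofs of it have been announced in recent preprints (see \cite{liu} and the references there). We make no use of them, and GRH is assumed only in Section \ref{sec:grh}.

The next section sketches the ideas. Full proofs follow, and the last section describes the cases that remain open.

\section{Overview of the method}

As an example, take $P=x^d-x-1$ with $d$ a large prime, and let $\alpha$ be a root. Consider the primes $p$ modulo which $P$ is irreducible, and put $q=p^d$. Modulo $p$ the term $a_n$ is the trace of $\gamma\alpha^n$ for some $\gamma\in\F_q^*$, so we want $\alpha$ to generate a large subgroup of $\F_q^*$.

This subgroup contains all the conjugates of $\alpha$, because they are the powers $\alpha^{p^i}$. In characteristic zero the conjugates generate a group of rank $r=d-1$. The classical argument \cite{matthews,erdos-murty} then gives an order of about $p^{r/(r+1)}$ or more for almost all $p$. This is less than $p$, which is too small for our purpose.

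We obtain $p^{r/2-\varepsilon}$ instead. Fix the Frobenius element $\sigma$. Since $\alpha$ has norm one, we can define $\alpha^f$ for $f\in\Z[\zeta_d]$ by letting $\zeta_d$ act as $\sigma$. Form an $n\times n$ determinant with entries $\alpha^{fg}$, where $f$ and $g$ have size about $n^{1/r}$. Its logarithmic height is $O(n^{1+2/r})$. If $\alpha$ has order at most $n/2$ modulo a prime with Frobenius $\sigma$, then the matrix has at most $n/2$ different rows modulo that prime. The prime therefore divides the determinant at least $n/2$ times. If the determinant is non-zero, there are only $O(n^{2/r})$ such primes.

An order of nearly $p^{(d-1)/2}$ is still short of the $p^{d/2+1}$ needed for the classical equidistribution estimates \cite[Chapter 8]{lidl}. It is, however, at least a fixed power of $q$. A theorem of Bourgain and Chang \cite{BC} then bounds the normalized exponential sums by $q^{-\delta}$ with $\delta>0$ absolute. For large $d$ this is far below $1/p$, and equidistribution follows.

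For other types we work in a product of finite fields. We first shrink the fields by taking norms, extending the norm substitution of \cite{jarviniemi}. We then remove the unwanted factors by the Cauchy--Schwarz inequality, losing a constant factor in the exponent at each step. We can afford about $\log\ell$ steps, which explains \eqref{eq:criterion}.

Section \ref{sec:order} contains the bound for orders and Section \ref{sec:sums} the exponential sum estimates. We prove Theorem \ref{thm:general} in Section \ref{sec:red} and Theorem \ref{thm:main} in Section \ref{sec:conclude}. Theorem \ref{thm:grh} is proved in Section \ref{sec:grh} by an argument closer to that of \cite{jarviniemi}.

\section{Large multiplicative orders}\label{sec:order}

Let $F/\Q$ be a finite Galois extension and let $\sigma\in\Gal(F/\Q)$ have order $N$. Let $\Ps$ be the set of unramified primes whose Frobenius class contains $\sigma$. For each $p\in\Ps$ fix a prime $\p\mid p$ of $F$ with Frobenius element $\sigma$. Whenever finitely many non-zero algebraic numbers have been fixed, we discard the finitely many $p$ above which they are not all units.

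For $v\in F^*$ and $f=\sum f_iX^i\in\Z[X]$ write $v^f=\prod_i\sigma^i(v)^{f_i}$. Then
\begin{equation}\label{eq:frob}
v^f\equiv v^{f(p)}\pmod{\p}.
\end{equation}
We write $\ord_\p(v)$ for the multiplicative order of $v$ modulo $\p$, and $\Phi_e$ for the $e$th cyclotomic polynomial. Implied constants in this section may depend on $F$ and on the algebraic number considered.

The next proof uses an interpolation determinant of the kind in Laurent's proof of the six exponentials theorem \cite{laurent}. As in Gallagher's larger sieve \cite{gallagher}, we collect divisibility from many primes at once.

\begin{lemma}\label{lem:det}
Suppose that $u\in F^*$ is not a root of unity and that $u^{\Phi_e}=1$. For $y\ge1$, the number of $p\in\Ps$ with $\ord_\p(u)\le y$ is $O(y^{2/\varphi(e)})$.
\end{lemma}

\begin{proof}
Put $r=\varphi(e)$ and $\mathcal O=\Z[X]/(\Phi_e)\cong\Z[\zeta_e]$, so that $u^f$ is defined for $f\in\mathcal O$. Identify $\mathcal O$ with $\Z^r$, with the standard inner product and norm.

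By Kronecker's theorem there is an absolute value on $F$, extending one of the standard absolute values of $\Q$, with $|u|\ne1$. Then $\lambda(f)=\log|u^f|$ is a non-zero additive function on $\mathcal O$. We claim that the real bilinear form $\lambda(fg)$ is non-degenerate.

Let $\lambda_1,\ldots,\lambda_t$ be a $\Z$-basis of $\lambda(\mathcal O)$. These are logarithms of positive algebraic numbers and are linearly independent over $\Q$. By Baker's theorem \cite[Theorem 2.1]{baker}, such logarithms are linearly independent over $\overline\Q$. Write $\lambda(f)=\sum_j\lambda_j\Tr(\theta_jf)$ with $\theta_j\in\Q(\zeta_e)^*$. Then
$$\lambda(fg)=\sum_{\tau:\Q(\zeta_e)\to\mathbb C}\Big(\sum_j\lambda_j\tau(\theta_j)\Big)\tau(f)\tau(g).$$
Every coefficient in parentheses is non-zero, which proves the claim.

Thus $\lambda(fg)=\langle f,Tg\rangle$ for an invertible real matrix $T$. Let $K_0$ be the covering radius of the lattice $T\Z^r$, and fix $K>K_0$ so large that
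\begin{equation}\label{eq:dominant}
\sum_{f\in\Z^r\setminus\{0\}}\exp\big(-(K-K_0)\|f\|^2\big)<1.
\end{equation}
For each $g\in\mathcal O$ choose $g^*\in\mathcal O$ with $Tg^*=2Kg+b_g$ and $\|b_g\|\le K_0$. Put
$$L=\lceil(2y)^{1/r}\rceil,\qquad n=L^r,\qquad \Delta=\det\big(u^{fg^*}\big)_{f,g\in\{1,\ldots,L\}^r}.$$

We show that $\Delta\ne0$. We have
$$\lambda(fg^*)=K\|f\|^2+\big(K\|g\|^2+\langle g,b_g\rangle\big)+D(f,g),$$
where
$$D(f,g)=-K\|f-g\|^2+\langle f-g,b_g\rangle\le-(K-K_0)\|f-g\|^2$$
and $D(f,f)=0$. If the absolute value is non-archimedean, the diagonal term in the expansion of $\Delta$ is therefore strictly larger than every other term. If it is archimedean, rescaling rows and columns gives a complex matrix whose entries have moduli $\exp D(f,g)$. This matrix is strictly diagonally dominant by \eqref{eq:dominant}. In both cases $\Delta\ne0$.

Let $\Sigma$ consist of the archimedean places of $F$ and the places at which some conjugate of $u$ is not a unit. Outside $\Sigma$ the number $\Delta$ is integral. Since $\|fg^*\|\ll L^2$, at each place $w\in\Sigma$ we have
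$$\log|\Delta|_w\le O(nL^2+\log n!)=O(nL^2).$$
Now let $\p\notin\Sigma$ and $\ord_\p(u)\le y$. Choose polynomial representatives for the elements of $\mathcal O$. By \eqref{eq:frob}, the reduction of row $f$ modulo $\p$ depends only on $f(p)$ modulo $\ord_\p(u)$. So there are at most $y\le n/2$ different rows modulo $\p$. Subtracting congruent rows shows that the $\p$-adic valuation of $\Delta$ is at least $n/2$. Summing over these primes, the product formula gives
$$\frac n2\sum_p\log p\ll nL^2.$$
The lemma follows, as $L^2\ll y^{2/r}$.
\end{proof}

\begin{lemma}\label{lem:order}
Let $v\in F^*$, let $r$ be the rank of the group generated by the numbers $\sigma^i(v)$, and let $0<\varepsilon<1$. For all but $O(x^{1-\varepsilon})$ primes $p\le x$ in $\Ps$ we have
$$\ord_\p(v)\gg p^{(1-\varepsilon)r/2}.$$
\end{lemma}

\begin{proof}
For $e\mid N$ put $v_e=v^{(X^N-1)/\Phi_e}$, so that $v_e^{\Phi_e}=1$. Let $\mathcal E$ be the set of $e$ for which $v_e$ is not a root of unity. The $\Q[X]$-module generated by $v$ in $F^*\otimes\Q$ is isomorphic to $\prod_{e\in\mathcal E}\Q(\zeta_e)$. Hence $r=\sum_{e\in\mathcal E}\varphi(e)$.

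By Lemma \ref{lem:det}, all but $O(x^{1-\varepsilon})$ of our primes satisfy $\ord_\p(v_e)>p^{(1-\varepsilon)\varphi(e)/2}$ for every $e\in\mathcal E$. By \eqref{eq:frob}, $\ord_\p(v_e)$ divides both $\ord_\p(v)$ and $\Phi_e(p)$. For $e\ne e'$, the number $\gcd(\Phi_e(p),\Phi_{e'}(p))$ divides a fixed non-zero resultant. Therefore $\ord_\p(v)\gg\prod_{e\in\mathcal E}\ord_\p(v_e)$.
\end{proof}

\section{Exponential sums over products of fields}\label{sec:sums}

In this section $q=p^\ell$ with $\ell\ge2$, and $\psi$ is a non-trivial additive character of $\F_q$. All constants are absolute, including those implicit in the words ``$q$ is large''. The symbol $\E$ denotes an average.

Call a tuple $(u_1,\ldots,u_t)$ in $\F_q^*$ \emph{separated} if $u_i^{p^a}/u_j^{p^b}$ has order at least $q^{1/10}$ whenever $0\le a,b<\ell$ and $(i,a)\ne(j,b)$.

\begin{lemma}[Bourgain--Chang]\label{lem:one}
There is $\delta_1\in(0,1/10]$ such that, if $q$ is large and $(u)$ is separated, then $|\E_{h\in\langle u\rangle}\psi(\xi h)|\le q^{-\delta_1}$ for all $\xi\in\F_q^*$.
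\end{lemma}

\begin{proof}
The main theorem of \cite{BC} states the following. For each $\varepsilon>0$ there is $\delta>0$ such that $\sum_{x\in\F_q}\psi(\xi x^n)\ll_\varepsilon q^{1-\delta}$ for $\xi\ne0$, provided that $n\mid q-1$ and
$$\gcd\Big(n,\frac{q-1}{p^a-1}\Big)<q^{1-\varepsilon}p^{-a}$$
for all proper divisors $a$ of $\ell$. Let $n$ be the index of $\langle u\rangle$ in $\F_q^*$. The gcd equals $(q-1)/(p^a-1)$ divided by the order of $u^{p^a-1}$. So the condition holds with $\varepsilon=1/20$ for large $q$.
\end{proof}

We need a version for several fields. Estimates of this kind are due to Bourgain, for prime fields in \cite{mordell} and for finite commutative rings in \cite{rings}. As the dependence on the number of factors matters here, we give proofs. We follow Bourgain's plan of treating two factors first, and use the arguments on large Fourier coefficients and on dilates from \cite{BGK,BKT}.

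We use three standard facts about finite non-empty sets in an abelian group \cite[Chapters 2 and 6]{tao-vu}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) If $x_1-x_2=x_3-x_4$ has at least $|\Gamma|^3/K$ solutions in $\Gamma$, then some $X\subset\Gamma$ satisfies $|X|\ge(2K)^{-O(1)}|\Gamma|$ and $|X+X|\le(2K)^{O(1)}|X|$.
\item (Pl\"unnecke--Ruzsa) If $|X+X|\le K|X|$, then any set $X\pm\cdots\pm X$ with $j$ terms has at most $K^j|X|$ elements.
\item (Ruzsa covering) A set $U$ is covered by at most $|U+V|/|V|$ translates of $V-V$.
\end{itemize}

\begin{lemma}\label{lem:two}
There is $\delta\in(0,\delta_1]$ with the following property. Let $q$ be large, let $(u_1,u_2)$ be separated, and let $H$ be the cyclic subgroup of $(\F_q^*)^2$ generated by $(u_1,u_2)$. Then
$$S(\xi):=\E_{h\in H}\psi(\xi_1h_1+\xi_2h_2)$$
satisfies $|S(\xi)|\le q^{-\delta}$ for all non-zero $\xi\in\F_q^2$.
\end{lemma}

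\begin{proof}
Otherwise there is a sequence of examples with $q\to\infty$ and $|S(\xi^0)|=q^{-o(1)}$ for some $\xi^0\ne0$. By Lemma \ref{lem:one} we may assume that both coordinates of $\xi^0$ are non-zero. Write $A\lesssim B$ for $A\le q^{o(1)}B$; all such estimates below are uniform in the elements involved. We shall show that a large part of $H$ lies on the graph of an automorphism of $\F_q$.

\emph{The large values of $S$.} Fix an integer $k\ge3/\delta_1$ and let $j\in\{k,k+1\}$. Let $z=(z_1,z_2)$ be a sum of $j$ random elements of $H$ minus a sum of $j$ more, all uniform and independent. The distribution of $z$ is invariant under multiplication by $H$. Hence
$$W_j(\eta):=\sum_{\xi_1\in\F_q}|S(\xi_1,\eta)|^{2j}=q\,\E\big[1_{z_1=0}\,\psi(\eta z_2)\big]=q\,\E\big[1_{z_1=0}\,S(0,\eta z_2)\big].$$
By Lemma \ref{lem:one} we get $W_j(\eta)\le W_j(0)=q\,\PP(z_1=0)\le2$, and also
$$|W_j(\eta)-q\,\PP(z=0)|\le2q^{-\delta_1}\qquad(\eta\ne0).$$
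Comparing with $\eta=\xi^0_2$ gives $W_{k+1}(\eta)\gtrsim1$ for all $\eta\ne0$, and this holds trivially for $\eta=0$. Since $W_k(\eta)\le2$, we obtain $\max_{\xi_1}|S(\xi_1,\eta)|\gtrsim1$ for every $\eta$.

Let $\Gamma_\rho=\{\xi:|S(\xi)|\ge\rho\}$, an $H$-invariant set. We have shown that $\Gamma:=\Gamma_\rho$ has at least $q$ elements for some $\rho\gtrsim1$. On the other hand, by the bound $W_k\le2$ and symmetry, any $\Gamma_{\rho'}$ has at most $2(\rho')^{-2k}$ points on each horizontal or vertical line. So $|\Gamma|\le|\Gamma_{\rho^2/2}|\lesssim q$.

For suitable numbers $\omega_\xi$ of modulus one we have $\rho|\Gamma|\le\E_h\sum_{\xi\in\Gamma}\omega_\xi\psi(\xi_1h_1+\xi_2h_2)$. By Cauchy--Schwarz,
$$\rho^2|\Gamma|^2\le\sum_{\xi,\xi'\in\Gamma}|S(\xi-\xi')|.$$
Thus at least $\rho^2|\Gamma|^2/2$ pairs have their difference in $\Gamma_{\rho^2/2}$. It follows that $x_1-x_2=x_3-x_4$ has $\gtrsim q^3$ solutions in $\Gamma$. We obtain $X\subset\Gamma$ with $|X|\gtrsim q$ and $|X+X|\lesssim q$. Both coordinate projections of $X$ have size $\gtrsim q$, by the bound for lines.

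\emph{Dilates.} Put $B=X-X$. For $z$ in the ring $\F_q^2$, let $\kappa(z)$ be the least number of translates of $B$ which cover $zB$. By the Pl\"unnecke--Ruzsa inequality and Ruzsa covering, $B+B$ is covered by $\lesssim1$ translates of $B$. Hence
\begin{equation}\label{eq:kappa}
\kappa(zz')\le\kappa(z)\kappa(z'),\qquad\kappa(z\pm z')\lesssim\kappa(z)\kappa(z').
\end{equation}
If $z=(0,z_2)$ with $z_2\ne0$, then $|X+zX|$ is at least the product of the sizes of the two projections of $X$. It is also at most $\kappa(z)|X+B|\lesssim\kappa(z)q$. Therefore
\begin{equation}\label{eq:axis}
\kappa((0,z_2))\gtrsim q\qquad(z_2\ne0).
\end{equation}

The sets $hX$ with $h\in H$ all lie in $\Gamma$, so $\E_h|X\cap hX|\ge|X|^2/|\Gamma|$ by Cauchy--Schwarz. Hence the set
$$Y=\{h\in H:|X\cap hX|\ge|X|^2/(2|\Gamma|)\}$$
has size $\gtrsim|H|$. It contains $(1,1)$. For $h\in Y$ and $V=X\cap hX$ we have $|hB+V|\le|B+X|\lesssim|V|$ and $V-V\subset B$. So $\kappa(h)\lesssim1$ by Ruzsa covering.

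\emph{The automorphism.} Let $Y_1\subset H_1$ be the first projections of $Y$ and $H$. Then $|Y_1|\gtrsim|H_1|\ge q^{1/10}$. For $\eta\ne0$, Cauchy--Schwarz and Lemma \ref{lem:one} give
$$\big|\E_{y,y'\in Y_1}\psi(\eta yy')\big|^2\le\frac{|H_1|}{|Y_1|}\,\E_{y\in H_1}\big|\E_{y'\in Y_1}\psi(\eta yy')\big|^2\le\frac{|H_1|}{|Y_1|}\Big(\frac1{|Y_1|}+q^{-\delta_1}\Big)\lesssim q^{-\delta_1}.$$
As $k\delta_1/2>1$, Fourier inversion shows that every $x\in\F_q$ is a sum of $k$ products of two elements of $Y_1$. Lifting these elements to $Y$ and using \eqref{eq:kappa}, we find $\theta(x)\in\F_q$ with $\kappa((x,\theta(x)))\lesssim1$.

By \eqref{eq:kappa}, for $x,x'\in\F_q$ and $h\in Y$, each of
$$\big(0,\theta(x+x')-\theta(x)-\theta(x')\big),\qquad\big(0,\theta(xx')-\theta(x)\theta(x')\big),\qquad\big(0,h_2-\theta(h_1)\big)$$
has $\kappa\lesssim1$. By \eqref{eq:axis} they all vanish. In particular $\theta(1)=1$, so $\theta$ is a field automorphism, say $\theta(x)=x^{p^a}$. Thus $Y$ lies in the subgroup $\{h\in H:h_2=h_1^{p^a}\}$. The index of this subgroup is the order of $u_2/u_1^{p^a}$, which is at least $q^{1/10}$. This contradicts $|Y|\gtrsim|H|$.
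\end{proof}

In the next lemma nothing is assumed about the orders in the small factors.

\begin{lemma}\label{lem:many}
There is a constant $C\ge2$ with the following property. Let $q$ be large, let $R=R_0\times\cdots\times R_m$ be a product of finite commutative rings, and let $u=(u_0,\ldots,u_m)$ be a unit of $R$. Suppose that $R_0=\F_q$, that $(u_0)$ is separated, and that for each $j\ge1$ either
\begin{itemize}
\item $|R_j|\le q^{1/2}$, or
\item $R_j=\F_q$ and $(u_0,u_j)$ is separated.
\end{itemize}
Then every additive character $\chi$ of $R$ which is non-trivial on $R_0$ satisfies
$$\big|\E_{h\in\langle u\rangle}\chi(h)\big|\le2q^{-1/C^{m+1}}.$$
\end{lemma}

\begin{proof}
Put $H=\langle u\rangle$ and $k=\lceil2/\delta\rceil$. Let $\rho_j$ be the maximum of $|\E_{h\in H}\chi(h)|$ over the characters which are non-trivial on $R_0$ and trivial on $R_{j+1},\ldots,R_m$. By Lemma \ref{lem:one}, $\rho_0\le q^{-\delta}$.

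Fix $j\ge1$. Let $z$ be a sum of $k$ independent uniform elements of $H$. Let $z'$ be a conditionally independent copy of $z$ given the coordinate $z_j$, so that $z'_j=z_j$. Then
$$\PP(z_0=z_0')=\sum_{x,y}\frac{\PP(z_0=x,\ z_j=y)^2}{\PP(z_j=y)}\le|R_j|\max_{x,y}\PP(z_0=x,\ z_j=y),$$
where $y$ runs over the values taken by $z_j$. By Fourier inversion and Lemma \ref{lem:one}, the maximum is at most $q^{-1}+q^{-k\delta}\le2/q$. If $(u_0,u_j)$ is separated, Lemma \ref{lem:two} bounds it by $2/q^2$. In both cases $\PP(z_0=z_0')\le2q^{-1/2}\le q^{-\delta}$.

Let $\chi$ attain $\rho_j$. For every $h\in H$ we have $|\E_z\chi(hz)|=\rho_j^k$. Conditioning on $z_j$ and applying Cauchy--Schwarz gives
$$\rho_j^{2k}\le\E_{z,z'}\,\chi\big(h(z-z')\big).$$
Now average over $h\in H$. The character $x\mapsto\chi(x(z-z'))$ is trivial on $R_j,\ldots,R_m$, and it is non-trivial on $R_0$ unless $z_0=z_0'$. Hence
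$$\rho_j^{2k}\le\rho_{j-1}+q^{-\delta}.$$
By induction $\rho_j\le2q^{-\delta/(2k)^j}$. Take $C=2k$.
\end{proof}

\section{Reduction to an exponential sum}\label{sec:red}

From now on $(a_n)$ is generic and $F$ is the splitting field of $P$. We have
$$a_n=\sum_{i=1}^d\gamma_i\alpha_i^n,$$
where the $\alpha_i$ are the roots of $P$. The Galois group permutes the coefficients $\gamma_i\in F$ in the same way as the roots. In particular they are all non-zero.

We need the following observation from \cite{jarviniemi}:
\begin{equation}\label{eq:indep}
\text{if }\alpha_1^{f_1}\cdots\alpha_d^{f_d}\text{ is a root of unity, with }f_i\in\Z,\text{ then }f_1=\cdots=f_d.
\end{equation}
Indeed, dividing the product by its image under the transposition $(i\ j)$ shows that $(\alpha_i/\alpha_j)^{f_i-f_j}$ is a root of unity.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $c_0=1/(8\log C)$, with $C$ as in Lemma \ref{lem:many}. Assume that $\ell=d_1$, and put $g_i=\gcd(d_i,\ell)$. As $g_1=\ell$, condition \eqref{eq:criterion} forces $\ell\ge C^8>9$.

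Let $\sigma$ have cycle type $(d_1,\ldots,d_s)$ and order $N$. Up to finitely many primes, $\Ps$ is the set of primes of this type. Number the roots so that $\alpha_i$ lies in the $i$th cycle for $i\le s$. Put
$$\Psi=\frac{X^N-1}{X^\ell-1},\qquad u_i=\alpha_i^{\Psi}\quad(1\le i\le s).$$
Both $\sigma^\ell$ and $\sigma^{d_i}$ fix $u_i$. So the reduction of $u_i$ modulo $\p$ lies in $\F_{p^{g_i}}$.

Let $I=\{i:\ell\mid d_i\}$. We show that $(u_i)_{i\in I}$ is usually separated in $\F_q$, where $q=p^\ell$. For $i\in I$ and $0\le a<\ell$, the number $\sigma^a(u_i)$ is a product of positive powers of the roots $\sigma^t(\alpha_i)$ with $t\equiv a\pmod\ell$. Different pairs $(i,a)$ involve disjoint sets of roots.

Let $v=\sigma^a(u_i)/\sigma^b(u_j)$ for two different such pairs. The exponent vectors in $\Z^d$ of the numbers $\sigma^t(v)$ span a space of dimension $\ell$ if $i\ne j$, and of dimension $\ell-\gcd(a-b,\ell)\ge\ell/2$ if $i=j$. By \eqref{eq:indep}, these numbers generate a group of rank at least $\ell/2-1\ge\ell/3$. Lemma \ref{lem:order} with $\varepsilon=1/4$ gives $\ord_\p(v)\gg q^{1/8}$, apart from $O(x^{3/4})$ primes $p\le x$. So, with $O(x^{3/4})$ exceptions, $p$ is large and the reduction of $(u_i)_{i\in I}$ is separated. Fix such a prime $p$.

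We apply Lemma \ref{lem:many} to $R=\prod_{i\le s}\F_{p^{g_i}}$ and the unit $(u_1,\ldots,u_s)$. Let $R_0$ be the factor $i=1$, and keep the other factors with $i\in I$ as they are. The remaining factors have degrees $g_i\le\ell/2$. Merge them into groups of total degree at most $\ell/2$, in such a way that at most one group has total degree $\le\ell/4$. The resulting number $m+1$ of factors satisfies
$$m+1\le\frac4\ell\sum_ig_i\le4c_0\log\ell.$$
Hence $C^{m+1}\le\sqrt\ell$, and the bound in Lemma \ref{lem:many} is at most $2p^{-\sqrt\ell}\le p^{-2}$.

By \eqref{eq:frob}, for $n\ge1$ and $t\ge0$ we have, modulo $\p$,
$$a_{n+t\Psi(p)}\equiv\sum_{i=1}^s\Tr_{\F_{p^{d_i}}/\F_p}\big(\gamma_i\alpha_i^nu_i^t\big).$$
For fixed $n$, the right side is an $\F_p$-linear form on $R$ evaluated at $(u_1,\ldots,u_s)^t$. This form is non-zero on $R_0$, because $d_1=\ell$ and $\gamma_1\alpha_1^n\not\equiv0$. So for every integer $b$ not divisible by $p$,
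$$\big|\E_t\exp\big(2\pi\mathrm i\,b\,a_{n+t\Psi(p)}/p\big)\big|\le p^{-2},$$
where the average is over a full period. Averaging over $n$ as well gives $|\E_n\exp(2\pi\mathrm i\,b\,a_n/p)|\le p^{-2}$. The theorem follows by Fourier inversion modulo $p$.
\end{proof}

\section{Concluding the proof of Theorem \ref{thm:main}}\label{sec:conclude}

By Theorem \ref{thm:general} and the Chebotarev density theorem, it suffices to prove the following. For large $d$, a uniformly random permutation in $S_d$ fails \eqref{eq:criterion}, with $\ell$ its greatest cycle length, with probability at most $d^{-c\log d}$.

The expected number of ordered $M$-tuples of distinct cycles with given lengths $j_1,\ldots,j_M$ is $1/(j_1\cdots j_M)$ if $\sum j_i\le d$, and zero otherwise. So for $J\subset\{1,\ldots,d\}$,
\begin{equation}\label{eq:cycles}
\PP(\text{at least $M$ cycles have length in }J)\le\frac1{M!}\Big(\sum_{j\in J}\frac1j\Big)^M.
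\end{equation}
In particular, for large $d$, the probability of having more than $d^{1/4}$ cycles is at most $2^{-d^{1/4}}$.

Suppose that there are at most $d^{1/4}$ cycles. Then $\ell\ge d^{3/4}$, and the terms with $\gcd(d_i,\ell)\le\sqrt\ell$ contribute at most $\ell$ to the sum in \eqref{eq:criterion}. If \eqref{eq:criterion} fails, more than $c_0\log\ell-1$ cycles therefore have length in
$$J_\ell=\{j\le d:\gcd(j,\ell)>\sqrt\ell\}.$$
For large $d$ this number is at least $M=\lceil(c_0/2)\log d\rceil$. By the divisor bound, for large $d$ and every integer $\ell\in[d^{3/4},d]$,
$$\sum_{j\in J_\ell}\frac1j\le\sum_{g\mid\ell,\ g>\sqrt\ell}\frac{1+\log d}{g}\le d^{-1/4}.$$
Apply \eqref{eq:cycles} to each $J_\ell$ and sum over $\ell$. For large $d$, the probability of failure is at most
$$2^{-d^{1/4}}+d^{1-M/4}\le d^{-(c_0/10)\log d}.$$
This proves Theorem \ref{thm:main}. \qed

\section{Further types under GRH}\label{sec:grh}

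To prove Theorem \ref{thm:grh} we reduce to a polynomial equation, as in \cite{jarviniemi}. We use the group of order $p+1$ as well as that of order $p-1$, and we replace the analysis of perfect powers by Hilbert irreducibility.

Let $K$ be the subfield of $F$ fixed by $\sigma$. For $p\in\Ps$, the prime $\p\cap K$ has norm $p$, and $\p$ is the only prime of $F$ above it. In this section $\ell$ denotes a prime.

The following lemma is proved by Hooley's method \cite{hooley}. For the case $\nu=1$ see \cite{lenstra,jarviniemi}, and for $\nu=-1$ in quadratic fields see \cite{roskamArtin}.

\begin{lemma}\label{lem:artin}
Assume GRH. Let $\nu\in\{1,-1\}$, and let $w\in F^*$ satisfy $\sigma(w)=w^\nu$ and not be a root of unity. For every $\eta>0$ there is an integer $h\ge2$ such that the primes $p\in\Ps$ for which
$$\iota(p):=(p-\nu)/\ord_\p(w)$$
does not divide $h$ have upper density at most $\eta$.
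\end{lemma}

\begin{proof}
By \eqref{eq:frob}, $\iota(p)$ is an integer. Let $z$ be large. Let $h$ be the product, over the primes $\ell\le z$, of the least power of $\ell$ exceeding $z^2$. If $\iota(p)\nmid h$, then either one of these prime powers divides $p-\nu$, or some prime $\ell>z$ divides $\iota(p)$. The first event has upper density $O(1/z)$. We count the primes $p\le x$ in the second.

If $\ell>x^{1/2}\log x$, then $\ord_\p(w)\le2x^{1/2}/\log x$. By Lemma \ref{lem:det} with $e=1$ or $2$, there are $O(x/\log^2x)$ such primes $p$ in total. If $x^{1/2}/\log^3x<\ell\le x^{1/2}\log x$, we use only that $p\equiv\nu\pmod\ell$. The Brun--Titchmarsh inequality bounds the total for this range by $O(x\log\log x/\log^2x)$.

Let $z<\ell\le x^{1/2}/\log^3x$. The field $M=F(\zeta_\ell,w^{1/\ell})$ is Galois over $K$, and has degree $\ell(\ell-1)$ over $F$ if $z$ is large. Suppose that $\ell\mid\iota(p)$. Then every root $v$ of $V^\ell-w$ satisfies $v^{p-\nu}\equiv1$ modulo every prime of $M$ above $\p$. Let $\tau$ be the Frobenius element over $K$ of such a prime. Then $\tau(v)$ and $v^\nu$ are congruent roots of $V^\ell-w^\nu$. This polynomial is separable modulo $\p$, so $\tau(v)=v^\nu$. Together with $\tau|_F=\sigma$, this determines $\tau$.

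Thus the Frobenius class of $\p\cap K$ in $M/K$ consists of a single element, which depends only on $\ell$. Also $\log|\operatorname{disc}M|\ll[M:\Q]\log\ell$ by \cite[\S1]{serre}. The Chebotarev theorem under GRH \cite[Th\'eor\`eme 4]{serre} therefore bounds the number of these $p\le x$ by
$$O\Big(\frac{x}{\ell^2\log x}+x^{1/2}\log x\Big).$$
The sum over $\ell$ is $O(x/(z\log x)+x/\log^2x)$. Altogether the upper density is $O(1/z)$.
\end{proof}

We also use Zannier's Hilbert irreducibility theorem for cyclic subgroups of tori \cite[Theorem 1]{zannier}, in the following polynomial form.

\begin{lemma}[Zannier]\label{lem:zannier}
Let $E$ be a number field and let $\omega_1,\ldots,\omega_r\in E^*$ be multiplicatively independent. Let $f\in E[X_1,\ldots,X_r,V]$ have degree $D\ge1$ in $V$. Suppose that $f(X_1^m,\ldots,X_r^m,V)$ is irreducible over $\overline\Q$ for every $m\ge1$. Then $f(\omega_1^n,\ldots,\omega_r^n,V)$ is irreducible of degree $D$ over $E$ for infinitely many $n\ge1$.
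\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:grh}]
Let $\sigma$ have one of the stated cycle types, and let $N$ be its order. We choose $\nu=\pm1$, put $\Psi=(X^N-1)/(X-\nu)$, and write
$$\alpha_i^\Psi=\beta w^{e_i}\qquad(1\le i\le d)$$
as follows.
\begin{itemize}
\item If $\sigma$ has two cycles, take $\nu=1$. Then $\alpha_i^\Psi$ is constant on each cycle. Call the two values $\beta$ and $\beta w$, so that $e_i=0$ on one cycle and $e_i=1$ on the other.
\item Otherwise $\sigma$ has exactly one even cycle, and we take $\nu=-1$. Along that cycle, $\alpha_i^\Psi$ alternates between two values $w$ and $w^{-1}$. On a cycle of odd length $j$ it equals $1$, since $X^j-1$ divides $\Psi$. Take $\beta=w^{-1}$. Then $e_i$ alternates between $2$ and $0$ on the even cycle, and equals $1$ elsewhere.
\end{itemize}
In both cases $\sigma(w)=w^\nu$. The exponent vector of $w$ has entries of both signs, so $w$ is not a root of unity by \eqref{eq:indep}.

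Fix $\eta>0$, take $h$ from Lemma \ref{lem:artin}, and define
$$f_n(V)=\sum_{i=1}^d\gamma_i\alpha_i^nV^{he_i}.$$
Suppose that $\iota(p)\mid h$, and that some $f_n$ has a root $v\in\overline\F_p$ modulo $\p$ with $v^{p-\nu}=1$. Then $v^h=w^t$ for some $t\ge0$, and \eqref{eq:frob} gives
$$a_{n+t\Psi(p)}\equiv\beta^tf_n(v)=0.$$
Since $\eta$ is arbitrary, it remains to find such a root for almost all $p\in\Ps$.

We claim that for any number field $E\supset F$, some $f_n$ is irreducible over $E$ and has degree $h$ or $2h$. The numbers $\omega_i=\alpha_i/\alpha_d$ with $i<d$ are multiplicatively independent by \eqref{eq:indep}. Put $X_d=1$. By Lemma \ref{lem:zannier}, it suffices to check that $\sum_i\gamma_iV^{he_i}X_i^m$ is irreducible over $\overline\Q$ for every $m$. Over $\overline\Q(V)$ it is the dehomogenization of a non-singular diagonal form in $d\ge3$ variables, and so it is irreducible. Its coefficients are coprime in $\overline\Q[V]$, since some $e_i$ is zero. Gauss's lemma proves the claim.

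Put $E_0=F$. Choose $f_{n_j}$ inductively by applying the claim to $E_{j-1}$, and let $E_j$ be its splitting field over $E_{j-1}$. The roots of $f_{n_j}$ are non-zero, as $h\ge2$. We have $\sigma f_n=f_n$ if $\nu=1$, and $(\sigma f_n)(V)=V^{2h}f_n(1/V)$ if $\nu=-1$. So the roots of $\sigma f_{n_j}$ are the $\nu$th powers of those of $f_{n_j}$. In particular each $E_j$ is Galois over $K$.

Call $\tau\in\Gal(E_j/K)$ \emph{bad} if it extends $\sigma$ and $\tau(v)\ne v^\nu$ for all roots $v$ of $f_{n_1}\cdots f_{n_j}$. The bad elements form a union of conjugacy classes, because $F/K$ is abelian and $\Gal(E_j/K)$ permutes these roots up to inversion.

Fix a root $v$ of $f_{n_j}$ and a bad element of $\Gal(E_{j-1}/K)$. By irreducibility, its extensions to $E_j$ send $v$ to each root of $\sigma f_{n_j}$ equally often. So a proportion at least $1/(2h)$ of them send $v$ to $v^\nu$. By induction, the proportion of bad elements in $\Gal(E_j/K)$ is at most $(1-1/(2h))^j$.

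By the Chebotarev density theorem over $K$, the primes $p\in\Ps$ for which $\p\cap K$ has bad Frobenius class in $E_j$ have upper density at most $(1-1/(2h))^j$. For all other large $p\in\Ps$, some root $v$ satisfies $v^p\equiv v^\nu$ modulo a prime above $\p$, as required. Letting $j\to\infty$ proves the first assertion.

For $d=4$, the types $(3,1)$ and $(2,2)$ have two parts, and the types $(4)$ and $(2,1,1)$ have exactly one even part. Only the completely split type remains, and it has density $1/24$.
\end{proof}

\section{Discussion}\label{sec:discussion}

The exceptional proportion $d^{-c\log d}$ in Theorem \ref{thm:main} is still much larger than the predicted $1/d!$. The loss comes from the exponential dependence on $m$ in Lemma \ref{lem:many}. The type consisting of $m$ equal parts $\ell$ has density $1/(\ell^mm!)$, and it fails \eqref{eq:criterion} once $m>c_0\log\ell$. For such $m$ of order $\log d$, this density is $d^{-O(\log d)}$. A more careful count in Section \ref{sec:conclude} would therefore not change the shape of the bound.

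For $d=3$ we do not improve on the bound $1/2$ of \cite{jarviniemi}. The missing non-split primes are those modulo which $P$ is irreducible. For almost all of them, Lemma \ref{lem:order} shows that $\alpha_1/\alpha_2$ has order at least $p^{1-\varepsilon}$. Gauss sums guarantee a zero of the sequence only when this order exceeds about $p^{3/2}$.

Finally, our arguments depend on a non-trivial action of Frobenius on the roots. They say nothing about the completely split primes. Even for $d=4$, we therefore do not know whether the set of prime divisors has a density.

\end{document}
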